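\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\U}{\mathcal U}\newcommand{\Rb}{\overline R}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\fn}{\mathfrak n}
\newcommand{\ff}{\mathfrak f}\newcommand{\fp}{\mathfrak p}\newcommand{\ft}{\mathfrak t}
\newcommand{\sO}{\mathsf O}\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dep}{dep}\DeclareMathOperator{\tp}{top}\DeclareMathOperator{\rank}{rank}

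\title[The uneven Broadhurst--Kreimer bound]{Multiple Eisenstein series and the uneven Broadhurst--Kreimer bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The uneven Broadhurst--Kreimer conjecture predicts the dimensions of the spaces of totally odd multiple zeta values in terms of cusp forms. We prove that in every weight the sum of these dimensions over all depths is at most the predicted one. The bound comes from multiple Eisenstein series, the analytic counterpart of multiple q-zeta values. We show that the Lie algebra generated by the zeta elements and by the weight two derivation of these series has exactly two relations for each cusp form, and no syzygies. The relations arise from rotating the order on a lattice. Their completeness is proved by reduction modulo $3$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Cusp forms enter the theory of multiple zeta values through relations that hold only modulo lower depth. For q-analogs they govern the dimensions in each weight, before any depth filtration is introduced. In this work we study the second phenomenon and use it to bound the first.

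\medskip
\paragraph{\textbf{Totally odd multiple zeta values.}}
Let $\mathcal A$ be the algebra of motivic multiple zeta values modulo $\zeta^{\mathfrak m}(2)$. Inside its depth-graded algebra, let $\mathcal A^{\rm odd}_{n,r}$ be the span of the classes of $\zeta^{\mathfrak m}(k_1,\dots,k_r)$ of weight $n$ with all $k_i\ge3$ odd. Put
\[
\sO=\frac{X^3}{1-X^2},\qquad \sS=\frac{X^{12}}{(1-X^4)(1-X^6)},\qquad
\sum_{n,r}b_{n,r}X^nY^r=\frac1{1-\sO Y+\sS Y^2}.
\]
The series $\sS$ counts the dimensions of the spaces $S_n$ of cusp forms for $\mathrm{SL}_2(\ZZ)$. Brown's \emph{uneven Broadhurst--Kreimer conjecture} \cite{br3} states that $\dim\mathcal A^{\rm odd}_{n,r}=b_{n,r}$. Brown also defined integer matrices $C_{n,r}$ with $\rank C_{n,r}\le\dim\mathcal A^{\rm odd}_{n,r}$, whose ranks should again be $b_{n,r}$.

The predicted upper bounds were obtained in depths $2$ and $3$ (\cite{gkz}, \cite{go}) and by Tasaka in depth $4$ \cite{ta}. In general the difficulty is to show that the period polynomial relations of Ihara and Takao have no unexpected syzygies, compare \cite{el}. Our main result involves all depths.

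\begin{thm*}[Theorem \ref{main}]
For all $n$ and $d$, we have
\[
\sum_{r\ge0}\dim\mathcal A^{\rm odd}_{n,r}\le\sum_{r\ge0}b_{n,r},\qquad\qquad
\sum_{r\ge d}\rank C_{n,r}\le\sum_{r\ge d}b_{n,r}.
\]
\end{thm*}

\noindent
The first bound passes to real multiple zeta values. It also shows that in each weight the conjecture is equivalent to the lower bounds $\dim\mathcal A^{\rm odd}_{n,r}\ge b_{n,r}$ alone. We do not obtain the upper bound for each depth separately.

\medskip
\paragraph{\textbf{Multiple q-zeta values and multiple Eisenstein series.}}
Burmester's balanced multiple q-zeta values \cite{bu2} were introduced to describe the relations among multiple q-zeta values and multiple Eisenstein series in a weight-graded way. The resulting formal algebra is governed by a Lie algebra (\cite{bka}, \cite{bb}). The dimension conjectures of Okounkov \cite{ok} and Bachmann--K\"uhn \cite{bk} suggest that the relevant Lie algebra is generated by elements of odd weight and by the weight two operator $\delta$ of \cite{bim}, with relations counted by period polynomials \cite[Conjecture 1.22]{bu1}.

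We consider indices with all entries at least $2$. For these, the multiple Eisenstein series give the weight-graded version of the q-series \cite{bkan}. Let $L$ be the Lie algebra of operators on such indices generated by the transposes of $\delta$ and of the infinitesimal Goncharov coactions (Definition \ref{def L}).

\begin{thm*}[Theorem \ref{presentation}]
The spaces $H_1(L)$ and $H_2(L)$ have Hilbert series $X^2+\sO$ and $2\sS$, and $H_i(L)=0$ for $i\ge3$. The enveloping algebra of $L$ has Hilbert series $1/(1-X^2-\sO+2\sS)$.
\end{thm*}

\noindent
Up to the factor counting modular forms, this is the series predicted in \cite{ok}. The link between the two theorems is that $\delta$ acts by concatenation. The ideal it generates is therefore a free Lie algebra, and this forces the quotient by $\delta$ to have no syzygies either.

\medskip
\paragraph{\textbf{The method.}}
We identify the reduction of $L$ modulo $3$ with a subalgebra of codimension $2$ in an explicit Lie algebra with six generators. Reduction modulo a small prime was used for multiple zeta values by Deligne \cite{de} and Brown \cite{br1}, and in the recent proof of the Deligne--Drinfeld conjecture (\cite{op}, \cite{wi}). Here we have no usable formula for the generators of large weight. Most of them are instead pinned down by the cusp form relations, and the rest by the integrality of three Fourier coefficients.

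\medskip
\paragraph{\textbf{Structure of the paper.}}
Section \ref{sec L} defines $L$, and Section \ref{sec orders} constructs its relations. Sections \ref{sec three} and \ref{sec div} are purely algebraic and treat the Lie algebra in characteristic $3$. The two are compared in Sections \ref{sec red} and \ref{sec pres}. Section \ref{sec odd} returns to multiple zeta values.

\section{A Lie algebra of operators on words}\label{sec L}

\noindent
Let $R=\CC\langle a_2,a_3,\dots\rangle$. The letter $a_k$ has \emph{weight} $k$, and the \emph{depth} of a word is its length. A hat denotes completion for the weight. The coefficient of $a_{k_1}\cdots a_{k_d}$ in $r$ is written $r[k_1,\dots,k_d]$, and for an operator $u$ we put $u[\dots]=(u1)[\dots]$. Let
\[
A(z)=1+\bar A(z)=1+\sum_{k\ge2}a_kz^{-k}.
\]
We make $R$ a Hopf algebra by declaring $A(z)$ grouplike. An element of $\widehat R$ is then grouplike if and only if its coefficients satisfy the stuffle product formula.

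The \emph{translation} $r\mapsto r(z)$ is the algebra morphism $R\to R[z]$ with $A(w)\mapsto A(w+z)$, that is,
\[
a_n(z)=\sum_{k=2}^n\binom{n-1}{k-1}(-z)^{n-k}a_k .
\]
Laurent series in $z$ are understood weight by weight, and are \emph{regular} if they have no pole at $0$. Let $\beta$ be the anti-automorphism of $R$ with $\beta(A(z))=A(-z)$. A \emph{framed automorphism} is an operator $r\mapsto\alpha(r)\Phi$ on $\widehat R$, where $\Phi$ has constant term $1$ and the algebra automorphism $\alpha$ is the identity modulo higher weight.

For grouplike $\Phi$, induction on the weight gives a unique factorization
\[
\Phi(z)A(z)=\Big(1+\sum_{k\ge1}\alpha_\Phi(a_k)z^{-k}\Big)\Psi(z)
\]
with $\Psi$ regular and both factors equal to $1$ in weight zero. Here $a_1$ is an auxiliary letter, which does not belong to $R$. Extend $\alpha_\Phi$ multiplicatively and put $O(\Phi)(r)=\alpha_\Phi(r)\Phi$ for $r\in\widehat R$ and for $r=a_1$. This is a form of the product of bimoulds studied in \cite{bb}, \cite{bka}.

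\begin{lem}\label{lem O}
The map $O$ extends to a weight-homogeneous linear map on $R$. For a word $w$ of depth $d$, the operator $O(w)$ has integer coefficients and raises the depth by at least $d$. The part raising it by exactly $d$ is
\begin{equation}\label{O gr}
a_{k_1}\cdots a_{k_n}\mapsto\sum\ \prod_{i=1}^n\Big([z^{-k_i}]\,w_{(2i-1)}(z)\,\bar A(z)\,(Sw_{(2i)})(z)\Big)\cdot w_{(2n+1)},
\end{equation}
formed with the coproduct and antipode for which all letters are primitive.
\end{lem}

\begin{proof}
The coefficients of $O(\Phi)$ are integer polynomials in those of $\Phi$. A monomial of total depth $d$ occurs only in terms that raise the depth by at least $d$. Equality holds for the terms coming from the part of the first factor that is linear in $\bar A$, which is the polar part of $\Phi(z)\bar A(z)\Phi(z)^{-1}$. The stuffle product rewrites such a monomial as the shuffle product plus an integer combination of coefficients of smaller depth.
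\end{proof}

Let $\mathcal G$ be the set of operators $O(\Phi)$, with $\Phi$ grouplike, such that $\alpha_\Phi(a_1)=0$ and $\alpha_\Phi$ is a Hopf automorphism commuting with translation. Applying $\alpha_\Phi$ to the factorization of $\Phi'(z)A(z)$ shows that $gO(\Phi')=O(g\Phi')$ for $g\in\mathcal G$. Hence $\mathcal G$ is a prounipotent group, stable under rescaling by the weight. It contains $e^{t\delta}$, where
\[
\delta(r)=a_2r .
\]

In ordered products the larger index always stands on the left. For $\omega\in\CC^\times$ put
\[
\Psi_k(z)=\sum_{n\in\ZZ}(z+n\omega)^{-k},\qquad B(z)=1+\sum_{k\ge2}a_k\Psi_k(z),\qquad\Phi_\omega=\prod_{n>0}A(n\omega).
\]
The product $\prod_{n\in\ZZ}A(z+n\omega)$ is periodic and tends to $1$ at both ends of the cylinder. So it equals $\alpha_\omega(B(z))$ for a unique automorphism $\alpha_\omega$. Let $T_\omega(r)=\alpha_\omega(r)\Phi_\omega$.

\begin{lem}
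The operator $W_\omega=T_\omega T_{-\omega}^{-1}$ lies in $\mathcal G$, and its automorphism commutes with $\beta$. We have $W_\omega=\exp(\sum_{k\ge3\text{ odd}}\omega^{-k}s_k)$ with $s_k$ of weight $k$ and $s_k[k]=2\zeta(k)$.
\end{lem}

\begin{proof}
Both $\alpha_{\pm\omega}$ commute with $\beta$ and with translation. Both carry the coproduct making $B(z)$ grouplike to that of $R$. Writing $W_\omega(r)=\alpha(r)\Phi$, we see that $\alpha$ is a Hopf automorphism and that $\Phi=\alpha(\Phi_{-\omega})^{-1}\Phi_\omega$ is grouplike. The identity $\alpha\alpha_{-\omega}=\alpha_\omega$ says that $\alpha(\Phi_{-\omega}(z)A(z))$ and $\Phi_\omega(z)A(z)$ differ by a regular right factor. Thus $W_\omega=O(\Phi)\in\mathcal G$. The rest follows from homogeneity and $W_{-\omega}=W_\omega^{-1}$.
\end{proof}

\begin{defi}\label{def L}
Let $L$ be the Lie algebra generated by $\delta,s_3,s_5,\dots$, and let $\U=U(L)$.
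\end{defi}

Every element of $L$ has the form $r\mapsto Dr+r\psi$, with $D$ a derivation and $\psi$ primitive. It is determined by $\psi$. It is also determined by $D$, as one sees by applying \eqref{O gr} to a large letter. The map $u\mapsto u1$ is therefore an injective morphism of coalgebras $\U\to R$, and
\begin{equation}\label{equiv}
uO(r)=O(ur),\qquad u=O(u1),\qquad O(u1)(a_1)=0\qquad(u\in\U).
\end{equation}
Conjugating $D$ by $\beta$ gives an automorphism $\iota$ of $L$ with $\iota(\delta)=-\delta$ and $\iota(s_k)=s_k$. If we write $v_1^{i-1}v_2^{j-1}$ for $a_ia_j$ and omit pure powers, the depth two part of $s_k(a_l)/2\zeta(k)$ is
\begin{equation}\label{depth two}
(v_1-v_2)^{k-1}(v_2^{l-1}-v_1^{l-1})+v_1^{l-1}v_2^{k-1}.
\end{equation}

The operator $T_1$ describes the Fourier expansion of multiple Eisenstein series. By \cite{bt} it is the transpose of Goncharov's coproduct, with one factor evaluated at the multiple zeta values. So $W_1$ is the action of the single-valued element \cite{br2} of the motivic Galois group. As $\zeta(k)\ne0$, the $s_k$ come from a system of generators of the motivic Lie algebra $\fg^{\mathfrak m}\otimes\CC$.

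We need two facts in low weight. Both rest on evaluations that follow from the double shuffle relations \cite{bbv} and hence hold for motivic values.

\begin{lem}\label{lem low}
The element $s_7(1)/2\zeta(7)$ has coefficients in $\ZZ[\frac12]$. Every $u\in\U$ satisfies
\[
47\,u[9]=3\big(u[4,2,3]+2u[3,3,3]-4u[7,2]\big).
\]
\end{lem}

\begin{proof}
The coefficient of $\zeta(7)$ is $-11,17,-18,10$ in the four relevant double zeta values, and $\frac{157}{16},\frac{75}8,-\frac{291}{16}$ in the three triple ones. In weight $9$ we have
\[
47\zeta(9)-3\zeta(4,2,3)-6\zeta(3,3,3)+12\zeta(7,2)=18\zeta(4)\zeta(5)+22\zeta(3)\zeta(6).
\]
Since $\zeta(9)$, $\zeta(3)^3$ and $\zeta(2)\zeta(7)$ are absent on the right, the claim holds for $s_9$, $s_3^3$ and $s_7\delta$. The other monomials are $s_5\delta^2$, $s_3\delta^3$ and those beginning with $\delta$. Each word that they produce from $1$ begins with $a_2$, or ends in $a_2$ and has depth at least $3$.
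\end{proof}

\section{Orders on a lattice and cusp forms}\label{sec orders}

\noindent
Fix a lattice $\Lambda\subset\CC$. A generic angle $\theta$ orders $\Lambda$ by the value of $\operatorname{Im}(\lambda e^{-i\theta})$. At the direction of a primitive vector $\omega$ there are two limiting orders $\theta=\arg\omega\mp0$. They order the rows $\lambda+\ZZ\omega$ in the same way, and the points within a row in opposite ways. For these orders define, row by row,
\[
\Phi(z)=\prod_{\lambda\succ0}A(z+\lambda),\qquad P(z)=\prod_{\lambda\in\Lambda}A(z+\lambda)=\Phi(z)A(z)\beta(\Phi(-z)).
\]
The coefficients of $\Phi(0)$ are multiple Eisenstein series, and $P$ is elliptic. Let $P_-$ and $P_0$ be the polar part and the constant term of $P$ at $0$. Let $G(\theta)$ be the framed automorphism with $1\mapsto\Phi(0)$ and $\alpha(\bar A)=P_-P_0^{-1}$.

The same construction, with one factor $B(z+\lambda)$ for each row, gives a framed automorphism $Q_\omega$. Then
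\[
G(\arg\omega-0)=T_\omega Q_\omega,\qquad G(\arg\omega+0)=T_{-\omega}Q_\omega .
\]
By the transformation law of $G_2$, the sum $\kappa_\omega=\sum_{\lambda\succ0}\lambda^{-2}$ equals $\pi\bar\omega/(2\omega\operatorname{vol}\Lambda)$ up to a constant independent of $\omega$. Put
\[
\widetilde G(\theta)=e^{-\kappa_\omega\delta}G(\theta),\qquad X_\omega=e^{-\kappa_\omega\ad\delta}\sum_k\omega^{-k}s_k .
\]

\begin{prop}\label{holonomy}
For limiting orders $\theta_0<\theta_1$ we have $\widetilde G(\theta_0)=\prod e^{X_\omega}\cdot\widetilde G(\theta_1)$. The product runs over the primitive $\omega$ with $\theta_0<\arg\omega<\theta_1$, with $\arg\omega$ increasing from left to right.
\end{prop}

\begin{proof}
Write $A(z+\lambda)=e^{a_2/\lambda^2}(1+r_\lambda)$. Each Taylor coefficient of $r_\lambda$ is $O(|\lambda|^{-3})$. Moving the exponentials to the left gives
\[
e^{-\kappa_\omega a_2}\Phi(z)=\prod_{\lambda\succ0}\big(1+e^{-S_\lambda a_2}r_\lambda e^{S_\lambda a_2}\big),\qquad
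S_\lambda=-\lambda^{-2}-\sum_{\nu\succ0}\big((\lambda+\nu)^{-2}-\nu^{-2}\big).
\]
The absolute values of the terms of $S_\lambda$ have sum $O(\log(2+|\lambda|))$. So this formula defines $\widetilde G(\theta)$ for every $\theta$, and each coefficient of $\widetilde G(\theta)$ is an absolutely convergent linear combination of indicator functions of arcs.

The same holds for $\prod_{\theta_0<\arg\omega<\theta}e^{X_\omega}$, since $X_\omega=O(|\omega|^{-3})$. Such functions form an algebra, and one without jumps is constant. Finally, $\prod_{\theta_0<\arg\omega<\theta}e^{X_\omega}\cdot\widetilde G(\theta)$ has no jumps, by the definition of $W_\omega$.
\end{proof}

\begin{prop}\label{relations}
In weight $n$, both eigenspaces of $\iota$ on $H_2(L)$ have dimension at least $\dim S_n$.
\end{prop}

\begin{proof}
Let $\mathfrak F$ be the free Lie algebra on $\delta,s_3,s_5,\dots$ and let $I$ be the kernel of $\mathfrak F\to L$. By the depth one parts and \eqref{depth two}, no element of $I$ involves one of the words $\delta$, $s_a$, $\delta s_a$. Hence $H_2(L)=I/[\mathfrak F,I]$. The following functionals vanish on $[\mathfrak F,I]$: the coefficient of $s_as_b$, and the sum of the coefficients of $\delta s_as_b$ and $\delta s_bs_a$. The first is even for $\iota$ and the second is odd.

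By Proposition \ref{holonomy}, all homogeneous parts of $\log\prod e^{X_\omega}$, taken over a full turn, lie in $I$. As $X_{-\omega}=-X_\omega$, its part of degree two in the $s_k$ is $\sum[X_\omega,X_{\omega'}]$, summed over $0\le\arg\omega<\arg\omega'<\pi$. Moreover $\kappa_\omega-\kappa_{\omega'}=\pi i\det(\omega,\omega')/\omega\omega'$, with the determinant taken in a basis of $\Lambda$. So, up to nonzero constants, the two functionals take the values
\[
\sum_{\substack{\lambda,\lambda'\in\Lambda\\ \det(\lambda,\lambda')>0}}\frac{\det(\lambda,\lambda')^e}{\lambda^{a+e}\,\lambda'^{\,b+e}}\qquad(e=0,1),
\]
where $a,b\ge3$ are odd and $a+b+2e=n$. These are double Eisenstein series in the sense of \cite{do}. It suffices to show that for each $e$ they span $S_n$.

The terms with determinant $1$ form the Petersson kernel of the critical value $L(f,a+e)$, up to a nonzero constant \cite{kz}. The whole sum arises from this kernel by applying $\sum_lT(l)\,l^{1+e-n}$, where $T(l)$ is the Hecke operator. The eigenvalues $L(f,n-1-e)$ of this operator are nonzero by the Euler product.

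If all the values $L(f,a+e)$ vanish, then the even period polynomial of $f$ is a multiple of $x^{n-2}-1$ (for $e=0$), or the odd one is a multiple of $x^{n-3}+x$ (for $e=1$). The first does not come from a cusp form \cite{kz}. The second violates the consequence $p(1)=2p(2)$ of the three-term relation. So $f=0$ by the Eichler--Shimura theorem.
\end{proof}

\section{A Lie algebra in characteristic $3$}\label{sec three}

\noindent
Let $\FF=\overline\FF_3$ and $\Rb=\FF\langle a_2,a_3,\dots\rangle$, now with all letters primitive. For a Lie algebra $\mathfrak h$ over $\FF$, let $\mathfrak h^{[3]}$ be the space of primitive elements of $U(\mathfrak h)$. It has a basis consisting of the $3^i$-th powers of a basis of $\mathfrak h$.

A primitive $\psi\in\Rb$ with $\psi(z)=\sum\psi_iz^i$ is \emph{admissible} if $\sum_{i\ge1}[\psi_i,a_{1+i}]=0$. For such $\psi$, formula \eqref{O gr} gives the operator
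\[
\psi^\sharp(r)=D_\psi r+r\psi=\psi r+\partial_\psi r,\qquad \partial_\psi a_j=\sum_{i\ge1}[\psi_i,a_{j+i}],\qquad D_\psi=\ad\psi+\partial_\psi .
\]
Admissibility says that $D_\psi\bar A$ is the whole polar part of $[\psi(z),\bar A(z)]$. Hence the derivation $D_\psi$ commutes with translation. If $\psi(z)=\psi$, then $\psi^\sharp$ is left multiplication by $\psi$, and we identify the two.

The elements
\[
x=a_2,\qquad y=a_4,\qquad m=[a_3,a_2],\qquad c=[x,y]
\]
are translation invariant. Further $a_3(z)=a_3+zx$, $a_5(z)=a_5-zy-z^3x$ and $a_7(z)=a_7+z^3y$. These three letters are admissible. We write $\sigma_k$, $D_k$, $\partial_k$ for their operators, so that
\[
\partial_3a_j=[x,a_{j+1}],\qquad\partial_5a_j=-[y,a_{j+1}]-[x,a_{j+3}],\qquad\partial_7a_j=[y,a_{j+3}].
\]
With $d=[a_3,y]+[x,a_5]$ and $d'=[a_7,x]+[y,a_5]$ one finds
\begin{gather}
D_3x=0,\qquad D_3y=D_5x=d,\qquad D_5y=D_7x=d',\qquad D_7y=0,\label{rel1}\\
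D_3m=-[x,c],\qquad D_5m=D_3d+[y,c],\qquad D_7m=D_5d-D_3d'.\label{rel2}
\end{gather}
The second line follows from the first together with $D_3a_3=c$, $D_5a_3+D_3a_5=0$ and $D_7a_3+D_5a_5+D_3a_7=0$.

Let $\fn$ be the Lie algebra generated by $x,y,m$ and all $D_wd$, $D_wd'$, where $w$ runs over the words in $3,5,7$. It is stable under the $D_k$. Let $\ff$ be the Lie algebra generated by $\sigma_3,\sigma_5,\sigma_7$, and put $\fg=\fn+\ff$.

We call $x$ and $y$ the \emph{special} letters. Let $K$ be the algebra generated by the other letters. Let $M$ be the span of the elements $t\cdot x$ and $t\cdot y$, where $t\in K$ acts by iterated commutators. By Lazard elimination, $M$ is a free $K$-module on $x,y$, and the words with $i$ special letters span $M^{\otimes i}\otimes K$. Let $\pi$ be the projection of this space onto $M^{\otimes i}$.

The $\partial_k$ never lower the number of special letters. The parts $\partial_k^0$ preserving this number kill $K$, and
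\begin{equation}\label{on M}
\begin{aligned}
\partial_3^0x&=-a_3\cdot x,&\quad\partial_5^0x&=a_5\cdot x+a_3\cdot y,&\quad\partial_7^0x&=-a_5\cdot y,\\
\partial_3^0y&=-a_5\cdot x,&\partial_5^0y&=a_7\cdot x+a_5\cdot y,&\partial_7^0y&=-a_7\cdot y.
\end{aligned}
\end{equation}
Put $\partial=\partial^0_3$. It is injective on $M$, so $M$ is a free $\FF[\partial]$-module. Let $E=\FF[\partial]x\oplus\FF[\partial]y$, which is a direct summand.

\begin{prop}\label{free}
The listed generators of $\fn$ form a basis of the right $\Rb$-module $\fn\Rb$.
\end{prop}

\begin{proof}
We have $\sigma_k(\nu r)=(D_k\nu)r+\nu\sigma_k(r)$. So modulo $\fn\Rb_{>0}$ the generators agree with
\begin{equation}\label{family}
x,\quad y,\quad a_3x,\quad\sigma_wd_0,\quad\sigma_wd_0',\qquad\text{where } d_0=a_3y-a_5x,\ \ d_0'=a_7x-a_5y .
\end{equation}
It suffices to prove that these are right independent.

Write $j-1=u_j+3w_j$ with $0\le u_j\le2$. The \emph{height} of a word $a_{j_1}\cdots a_{j_n}$ is
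\[
\Big(-\sum_iw_{j_i},\ \ w_{j_1},\ \ -u_{j_1},\ \ -\#\{\text{special letters}\}\Big),
\]
ordered lexicographically. Let $\tp(r)$ be the part of $r$ of greatest height.

The operators $\sigma_3,\sigma_5,\sigma_7$ raise $\sum w_{j_i}$ by $0,1,2$. The only exceptions are the terms where some $a_j$ with $u_j=2$ becomes $a_{j+1}$, and these have smaller height. Suppose $\tp(r)=a_jr_0$ with $j\ge5$. Comparing first letters gives
\[
\tp(\sigma_3r)=a_j\,\partial r_0,\qquad\tp(\sigma_5r)=a_{j+3}\,xr_0,\qquad
\tp(\sigma_7r)=\begin{cases}-a_{j+3}\,yr_0,&j\ge7,\\ \tp(a_7r),&j=5,\end{cases}
\]
where the first formula requires $\partial r_0\neq0$. So each $\sigma_wd_0$ and $\sigma_wd_0'$ has a top $a_jr_0$, and up to sign the first cases are as follows.
\[
\begin{array}{l|c|l}
\text{element}&j&\pi(r_0)\\\hline
\sigma_3^nd_0&5&\partial^nx\\
\sigma_3^nd_0'&7&\partial^nx\\
\sigma_3^n\sigma_7\sigma_3^ld_0&7&\partial^n(\ad a_3+\partial)^ld\\
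\sigma_3^n\sigma_5\sigma_3^ld_0&8&\partial^n(x\otimes\partial^lx)
\end{array}
\]
Note that $(\ad a_3+\partial)^ld\equiv a_3^{l+1}\cdot y$ modulo $\partial M$. Hence for $j=5,7,8$ the elements $\pi(r_0)$ form a basis of a direct summand $V_j$ of an $\FF[\partial]$-module $M^{\otimes i}$.

All remaining elements arise by repeatedly applying $\sigma_3^n\sigma_5$ or $\sigma_3^n\sigma_7$ to an element with $j\ge7$. This replaces $j$ by $j+3$, and a basis $(v)$ of $V_j$ by the elements $\partial^n(x\otimes v)$, $\partial^n(y\otimes v)$. These form a basis of the direct summand $V_{j+3}=E\otimes V_j$.

For each first letter $a_j$, the tails $r_0$ are thus part of a basis of the free right module $M^{\otimes i}\otimes\Rb$. So the tops of the elements \eqref{family} are right independent, and hence so are the elements.
\end{proof}

\begin{cor}\label{cor g}
The Lie algebras $\fn$ and $\ff$ are free, $\fg=\fn\rtimes\ff$, and $u\mapsto u1$ embeds $U(\fg)$ in $\Rb$. Every subalgebra of $\fg$ has homological dimension at most $2$. The subalgebra $\fk=\bigoplus_{n\ne4,6}\fg_n$ has an enveloping algebra with Hilbert series $1/(1-X^2-\sO+2\sS)$.
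\end{cor}

\begin{proof}
By Proposition \ref{free}, $\fn$ is free, and any lift of a basis of $\Rb/\fn\Rb$ is a basis of $\Rb$ over $U(\fn)$. Modulo the two-sided ideal $(x,y)\supset\fn\Rb$, the operator $\sigma_k$ is left multiplication by $a_k$. This gives the first assertions. The reciprocal of the Hilbert series of $U(\fg)$ is
\[
(1-X^2-X^4-X^5)(1-X^3-X^5-X^7)-X^7-X^9=(1-X^4)(1-X^6)(1-X^2-\sO+2\sS),
\]
and $\fg_4=\FF y$, $\fg_6=\FF c$.
\end{proof}

\begin{lem}\label{generation}
\begin{enumerate}
\item The Lie algebra $\fk$ is generated by $x$ and by bihomogeneous elements of odd weight. A generator of weight $a$ can be chosen of depth at least $1+(a-7)/4$, and at least $1+(a-7)/3$ if $a\le25$.
\item For odd $k\ge9$, the spaces $\fk_{k+1}$ and $\fk_{k+3}$ lie in the subalgebra generated by $\fk_{<k}$ and, if $k=6j+5$, by $(\ad c)^j\sigma_5$ and $(\ad c)^jm$.
\end{enumerate}
\end{lem}

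\begin{proof}
The odd part of $\fg$ generates a subalgebra $\fk_+$, which is an ideal. By \eqref{rel2}, the quotient is the Heisenberg algebra with basis $x,y,c$. So $\fk=\FF x\oplus\fk_+$, and $V=\fk_+/[\fk_+,\fk_+]$ is a Heisenberg module generated by $\sigma_3,\sigma_5,\sigma_7,m$. In $V$, \eqref{rel1} reads
\[
x\sigma_3=0,\qquad y\sigma_3=x\sigma_5=-d,\qquad y\sigma_5=x\sigma_7=-d',\qquad y\sigma_7=0.
\]
Hence $V$ is spanned by the $x^ic^j\sigma_k$ and the $x^ic^jy^lm$. This gives (1).

In even weight, $\fk_+$ is spanned by brackets of two odd elements. For (2) it therefore remains to treat $[\sigma_3,\fk_k]$. Let $Z$ be the space of $v$ of odd weight $\ge5$ such that $[\sigma_3,v]$ is a sum of brackets of elements of odd weights $\ge5$. It is stable under $\ad x$ and $\ad y$. The last relation in \eqref{rel2} gives $d'\in Z$. The first two, with $[y,[x,c]]=[x,[y,c]]$, give $[y,m]-[x,d]\in Z$.

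Modulo $Z$ we thus have $y\sigma_5=x\sigma_7=0$ and $ym=-x^2\sigma_5$. So $V/(Z+xV)$ is spanned by $\sigma_3$, $\sigma_7$ and the $c^j\sigma_5$, $c^jm$.
\end{proof}

\section{Dividing by $\sigma_3$}\label{sec div}

\noindent
We show that an admissible element whose bracket with $\sigma_3$ lies in $\fg^{[3]}$ must itself lie in $\fg^{[3]}$, with one family of exceptions.

\begin{lem}\label{inner}
If $r\in\Rb$ has weight $>3$ and $D_3r\in\fn\Rb$, then $r\in\fn\Rb$.
\end{lem}

\begin{proof}
The right ideal $I=\fn\Rb+a_3\Rb$ is stable under $D_3$. It is generated by \eqref{family} with $a_3x$ replaced by $a_3$. The tops of these generators are right independent, so they generate a right ideal $I'$ that contains the top of every element of $I$.

Suppose $r\notin I$. After changing $r$ modulo $I$, we have $\tp(r)=a_jr_0\notin I'$ with $j\ge5$. The part of $D_3r=\sigma_3r-ra_3$ of the same height is $a_j(\partial r_0-r_0a_3)$, and there is no higher part. Choose a $\partial$-stable complement of $V_j$, where $V_j=0$ if $a_j$ begins no top. It identifies $a_j\Rb/(I'\cap a_j\Rb)$ with a space $F\otimes K$ on which $\partial$ acts through $F$ alone. The map $r_0\mapsto\partial r_0-r_0a_3$ is injective there, as one sees from the longest words in $K$. So $D_3r\notin I$, a contradiction.

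We may thus assume $r=a_3r'$, where no word of $r'$ begins with $x$. Then $a_3D_3r'\in\fn\Rb$, so $D_3r'\in x\Rb$ by right independence. Encode $a_{j_1}x^{n_1}\cdots a_{j_l}x^{n_l}$, with all $j_i\ge3$, as $\prod v_i^{j_i-3}t_i^{n_i}$. Modulo $x\Rb$, the part of $D_3$ that raises the degree in $x$ is multiplication by $\sum_iv_i(t_{i-1}-t_i)$, where $t_0=0$. This is injective, so $r'=0$.
\end{proof}

\begin{lem}\label{lem M}
Let $G\in\ff^{[3]}$ be homogeneous of depth $n$, and suppose that $G(\partial_3^0,\partial_5^0,\partial_7^0)x\in K\cdot x$. Then $G\in\FF\sigma_3^n$.
\end{lem}

\begin{proof}
Let $u=\sum_k\partial_k^0u_k$ be a noncommutative polynomial of degree $n\geq1$, and write $u_kx=p_k\cdot x+q_k\cdot y$. By \eqref{on M},
\[
ux=\big(-p_3a_3+(p_5-q_3)a_5+q_5a_7\big)\cdot x+\big(p_5a_3+(q_5-p_7)a_5-q_7a_7\big)\cdot y .
\]
Call two polynomials $(u,u')$ of the same degree a \emph{pair} if $ux=t\cdot x$ and $u'x=t\cdot y$ for some $t\in K$. We claim that every pair is zero. This is clear in degree $0$.

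If $ux\in K\cdot x$, the formula shows that $(u_7,u_5)$ is a pair, so $u=\partial_3^0u_3$ by induction. If $u'x\in K\cdot y$, then $(u_5',u_3')$ is a pair, so $u'=\partial_7^0u_7'$. If moreover $(u,u')$ is a pair, then so is $(u_7',u_3)$. This proves the claim.

In particular $G\in\sigma_3U(\ff)$. By the restricted Poincar\'e--Birkhoff--Witt theorem, a primitive element of this right ideal is a polynomial in $\sigma_3$.
\end{proof}

\begin{thm}\label{division}
Let $\psi$ be admissible of weight $k>3$ with $[\sigma_3,\psi^\sharp]\in\fg^{[3]}$. Then $\psi^\sharp\in\fg^{[3]}$, or else $k$ is a power of $3$ and $\psi$ contains a word $a_J^{\,k/J}$ with $J\ge9$.
\end{thm}

\begin{proof}
We may assume that $\psi$ is homogeneous of depth $n$. Let $F\in\ff^{[3]}$ be the component of $[\sigma_3,\psi^\sharp]$ modulo $\fn^{[3]}$. Write $\rho(r)$ for right multiplication by $r$, and $H(z)$ for the conjugate of an operator $H$ by translation. Then
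\[
\sigma_3(z)=z\rho(x)+\sigma_3,\qquad\tau:=\sigma_5(z)+z^2\sigma_3(z)=z^2\sigma_3-z\rho(y)+\sigma_5,\qquad\sigma_7(z)=z^3\rho(y)+\sigma_7 .
\]
The operator $Y=\sum_{i\ge1}z^i\rho(\psi_i)$ satisfies
\begin{equation}\label{Y}
[\sigma_3(z),Y]\equiv F(z)\quad\text{modulo terms of degree $\le1$ in $z$}.
\end{equation}
Since $D_3\bar A=[a_3(z),\bar A]$, the operator $\sigma_3(z)$ commutes with $\rho(\bar A(z))$. It therefore commutes with
\[
Z=\sigma_3(z)-z^3\rho(\bar A(z))=D_3+O(z^{-1}).
\]

\emph{Step 1: $F\in[\sigma_3,\ff^{[3]}]$, unless $\psi\in\FF a_9$.} For $n=1$ this is clear from the weight, so let $n\ge2$.

We have $[\sigma_3,\rho(r)]=\rho(\partial_3r)$. The parts of the $\partial_3^lx$ and $\partial_3^ly$ with fewest special letters form a basis of $E$. So these elements freely generate a Lie algebra $\mathfrak e$. Consequently $\rho(x),\sigma_3,\rho(y)$ freely generate the restricted Lie algebra $\rho(\mathfrak e^{[3]})\oplus\bigoplus_i\FF\sigma_3^{3^i}$.

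Let $\mathfrak a$ be the $\FF[z^{\pm1}]$-span of the $G(z)$, $G\in\ff^{[3]}$. Write an element of $\mathfrak a$ in terms of $z,\sigma_3(z),\tau,\sigma_7(z)$ and give these the degrees $1,1,2,3$. By the freeness just noted, this formal degree equals the degree in $z$. The leading coefficients of elements of $\mathfrak a$ fill out the above restricted Lie algebra.

We claim that the degree of $Y$ can be lowered to $\le0$ by adding elements of $\mathfrak a+\sum_i\FF[z^{\pm1}]Z^{3^i}$ of depth $n$. Suppose that at some stage the leading term is $z^e(G+\rho(r))$, with $e\ge1$, $G\in\ff^{[3]}$ and $r$ primitive. The coefficient of $z^{e+1}$ in the bracket with $\sigma_3(z)$ shows, by \eqref{Y}, that
\[
\partial_{G1}(x)+[x,r]\in\mathfrak e^{[3]}.
\]
Look at the part with one special letter. In depth $\geq2$ we have $E\subset K\cdot x$, so Lemma \ref{lem M} gives $G\in\FF\sigma_3^n$. Using $z^eZ^n$ we may assume $G=0$.

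Let $r^{(i)}$ be the part of $r$ with the least number $i$ of special letters. If $i=0$, then $r^{(0)}\cdot x\in E$, so $r^{(0)}$ is a combination of $a_3^n$ and $a_5a_3^{n-1}$. Being primitive, it is a multiple of $a_3^n$ and $n$ is a power of $3$. We remove it using $z^{e-2n}\tau^n-z^eZ^n$, whose leading coefficient is $\rho(\sigma_3^n1)$.

If $i\ge1$, then $r^{(i)}\in M^{\otimes i}$ and $[x,r^{(i)}]\in E^{\otimes(i+1)}$. The centralizer of $x$ is $\FF[x]$, so $r^{(i)}\in E^{\otimes i}$. It is therefore the lowest part of an element of $\mathfrak e^{[3]}$, which we remove using $\mathfrak a$. Repeating this kills $r$ and proves the claim.

Hence $F(z)+[\sigma_3(z),a]$ has degree $\le1$ for some $a\in\mathfrak a$. Written in $\sigma_3(z),\tau,\sigma_7(z)$, its coefficient of $z^0$ has formal degree $\ge n+1$ and must vanish. Since $\sigma_5(z)=\tau-z^2\sigma_3(z)$, this says that $F\in[\sigma_3,\ff^{[3]}]$.

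\emph{Step 2.} No word $a_J^n$ with $J\ge9$ occurs in $U(\ff)1$. So we may subtract an element of $\ff^{[3]}$ and assume $F=0$.

Suppose that $\psi(z)$ has degree $e\ge1$. By \eqref{Y}, $\psi_e$ commutes with $x$, so $\psi_e=\lambda x^n$ with $\lambda\neq0$ and $n$ a power of $3$. Apply the same argument to $\psi(z)-\lambda z^k\bar A(z)^n$. For weight reasons, this series has degree $\le0$.

Now let the letters commute. The primitive element $\psi$ becomes a nonzero multiple of $a_J^n$ with $J=k/n$. The numbers $(-1)^j\binom{J-1}{j-1}$, $2\le j<J$, are then all equal and nonzero modulo $3$. Thus $3\nmid J-1$, and $3\mid\binom Jj$ for $2\le j\le J-2$. By Lucas' theorem, $J$ is a power of $3$. If $J\ge9$ we are in the exceptional case. If $J=3$, we subtract a multiple of $\sigma_3^n$ to remove the word $a_3^n$, and then the same argument forces $e=0$.

Finally, let $\psi(z)=\psi$. Then $D_3\psi\in\fn^{[3]}$, so $\psi\in\fn\Rb$ by Lemma \ref{inner}. A primitive element of $\fn\Rb$ lies in $\fn^{[3]}$.
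\end{proof}

\section{Reduction modulo $3$}\label{sec red}

\noindent
Extend the $3$-adic valuation to a valuation $v$ of $\CC\cong\overline{\mathbb Q}_3$, with $v(3)=1$ and residue field $\FF$. Fix a rational number $0<\varepsilon<\frac12$. For $r\in R$, let $\val(r)$ be the minimum of $v(r[w])+\varepsilon\dep(w)$ over all words $w$, and likewise for tensors. For an operator $H$, put $\val(H)=\inf_w\big(\val(Hw)-\varepsilon\dep w\big)$. After fixing compatible rational powers of $3$, the terms of minimal valuation give \emph{leading forms} over $\FF$. The leading forms of a finite-dimensional subspace span a space of the same dimension.

By Lemma \ref{lem O} and \eqref{equiv}, we have $\val(u)=\val(u1)$ for $u\in\U$. The leading forms of elements of $\U$ therefore make up a Hopf algebra $\gr\U$ of operators on $\Rb$. It embeds in $\Rb$ as a coalgebra.

Cubes of elements of positive weight vanish in the graded dual of $\Rb$, hence also in that of $\gr\U$. By \cite{mm}, $\gr\U$ is the restricted enveloping algebra of its space $\fp$ of primitive elements. Both duals are polynomial algebras truncated at cubes, so there is a coalgebra retraction $\Rb\to\gr\U$. Every element of $\fp$ is $\psi^\sharp$ for an admissible $\psi$, and comparing Hilbert series gives
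\begin{equation}\label{dims}
\dim\fp_n=\dim L_n+\dim\fp_{n/3}.
\end{equation}

We want to show that $\fp=\fk^{[3]}$. This section supplies the two extra families in Lemma \ref{generation}(2). The space $L_5\,1$ has dimension $2$, so it consists of all primitive elements of weight $5$.

\begin{lem}\label{fourier}
Let $\omega=2\pi i/\sqrt3$.
\begin{enumerate}
\item We have $O(\Phi_\omega)(a_1)=O(\Phi_\omega)(b)$ for some $b\in\widehat R$ with $3$-integral coefficients and of depth $\ge2$.
\item Let $h\in L$ be such that $h1$ is $a_3$, $a_5-\frac12(a_2a_3+a_3a_2)$ or $[a_3,a_2]$. There is an operator $\ft=h+(\text{higher weight})$ with $\val(\ft)\ge\val(h)$ and $O(\Phi_\omega)\,\ft\,O(\Phi_\omega)^{-1}\in\widehat L$.
\end{enumerate}
\end{lem}

\begin{proof}
As $v((n+1)!)\le n/2$, the series $(e^{\sqrt3z}-1)/\sqrt3z$ is $3$-integral. Hence so are the Laurent coefficients of the $\Psi_k$. Write $B(z)$ as $1+\sum_{k\ge1}b_kz^{-k}$ times a regular right factor. The automorphism $\varphi(a_k)=b_k$, $k\geq2$, is $3$-integral and is the identity modulo higher depth. Uniqueness of the factorization gives $O(\Phi_\omega)=T_\omega\varphi$, and gives (1) with $b=\varphi^{-1}(b_1)$. It also lets us replace $O(\Phi_\omega)$ by $T_\omega$ in (2).

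For (2), first take $\omega=2\pi i$, $\Lambda=\omega(\ZZ+\tau\ZZ)$ and $q=e^{2\pi i\tau}$. Proposition \ref{holonomy} for a half turn gives
\[
g:=T_\omega Q_\omega Q_{-\omega}^{-1}T_\omega^{-1}\in\exp\widehat L.
\]
Write $\log(Q_\omega Q_{-\omega}^{-1})=\sum_{n\ge1}q^n\ft_n$. Then $T_\omega\ft_nT_\omega^{-1}\in\widehat L$ for all $n$.

Introduce new letters by $B(z)=1+\sum_ka_k'\,e^z/(e^z-1)^k$. In these letters the two products over the rows, expanded in $e^z-1$, have coefficients in $\ZZ[[q]]$. The automorphism of $Q_\omega Q_{-\omega}^{-1}$ is characterized by taking one product to the other up to a constant right factor. So $Q_\omega Q_{-\omega}^{-1}$ has coefficients in $\ZZ[[q]]$ in the letters $a_k'$, and $\ft_1$, $\ft_2$, $\ft_3-\ft_1^3/3$ are $3$-integral in them. The change from $a_k$ to $a_k'$ preserves the depth, and its part of weight $w$ has $v\ge-w/2$.

We compute $g$ in weights $\le5$. Clearly $g[2]=0$. Put $\ell(r)=5r[5]-6r[2,3]-4r[3,2]$. We have $\ell(s_3a_2)=0$ and
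\[
5G_5-6G_{2,3}-4G_{3,2}=(2\pi i)^2\,q\tfrac{d}{dq}G_3
\]
(\cite{gkz}, \cite{bkm}). Reversing the order changes the sign of every multiple Eisenstein series of odd weight. Hence the functionals $[3]$, $[5]$, $\ell$ take the following values on $-T_\omega\ft_nT_\omega^{-1}$:
\[
\sum_{d\mid n}d^2,\qquad\frac1{12}\sum_{d\mid n}d^4,\qquad n\sum_{d\mid n}d^2 .
\]
So $-\ft_1$ begins with the first $h$. The combinations $5\ft_1-\ft_2$ and $10\ft_1-\ft_3$ begin in weight $5$, with $([5],\ell)=(1,5)$ and $(6,20)$. The determinant $-10$ is prime to $3$, so $3$-integral combinations of these begin with the other two $h$.

Passing to $\omega=2\pi i/\sqrt3$ multiplies the part of weight $w$ by $3^{w/2}$. After dividing by $3^{3/2}$ or $3^{5/2}$ we obtain $3$-integral operators $\ft$ that raise the depth. The term $\ft_1^3/3$ does no harm, as it begins in weight $9$. If $h1=[a_3,a_2]$, the part of $\ft$ raising the depth by exactly one begins in weight $\ge6$, so it has $v\ge\frac12>\varepsilon$. Thus $\val(\ft)\ge\val(h)$ in each case.
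\end{proof}

\begin{prop}\label{c power}
Let $j\ge1$ and assume $\fp_n=\fk_n^{[3]}$ for $n\le6j+3$. Then $(\ad c)^j\sigma_5$ and $(\ad c)^jm$ lie in $\fp$.
\end{prop}

\begin{proof}
Let $\omega=2\pi i/\sqrt3$ and $\Phi^0=e^{-\zeta(2)\omega^{-2}\delta}\,W_\omega^{-1/2}\Phi_\omega$. This grouplike element has only even weights, and $\Phi^0_2=0$. The stuffle product and $\zeta(4,2)=\zeta(3)^2-\frac43\zeta(6)$ give
\[
\Phi^0_4=\frac{\zeta(4)}{\omega^4}\Big(a_4-\frac{a_2^2}2\Big),\qquad
\Phi^0_6=\frac{\zeta(6)}{\omega^6}\Big(a_6-\frac{a_3^2}2+\frac{a_2a_4-4a_4a_2+a_2^3}3\Big).
\]
Both scalars are $3$-adic units. So $\Phi^0_6$ has valuation $2\varepsilon-1<0$ and its leading form is a multiple of $c$. We also write $c$ for $[a_2,a_4]\in R$.

We will choose $u\in\widehat\U$, equal to $1$ plus terms of even weight $\ge8$, such that $\Phi=u\Phi^0$ is dominated by powers of $c$. For any such $u$, put $\gamma=O(\Phi)$. The following hold.
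\begin{enumerate}
\item[(a)] $\Delta\Phi=J(\Phi\otimes\Phi)$, where $J=\Delta(u)(u\otimes u)^{-1}$.
\item[(b)] $\gamma(a_1)=\gamma(b)$ and $\gamma\ft\gamma^{-1}\in\widehat\U$, by \eqref{equiv} and Lemma \ref{fourier}.
\item[(c)] The coefficient of $a_4^n$ is $3$-integral in $\Phi$, and vanishes on $\U_{4n}1$.
\end{enumerate}
For (c), note that on grouplike elements this coefficient is a polynomial in the coefficients $[4l]$, which are invariant under $\exp\widehat L$. Its value on $\Phi_\omega$ is $2^{2n+1}\pi^{4n}/\big((4n+2)!\,\omega^{4n}\big)$.

Along the way we choose scalars $g_i$ such that $\theta_i=-\val(g_ic^{3^i})$ satisfies $\theta_i>3\theta_{i-1}$. We start with $g_0=\zeta(6)/3\omega^6$. If $\lfloor w/6\rfloor=\sum j_i3^i$ in base $3$, put
\[
\nu_w=\sum_ij_i\theta_i,\qquad e_w=\prod_i\frac{(g_ic^{3^i})^{j_i}}{j_i!}\ \text{ if }6\mid w,\qquad e_w=0\ \text{ otherwise}.
\]
Call a vector, tensor or operator of weight $w>0$ \emph{small} if its valuation is $\ge-\nu_w$, with strict inequality when $6\mid w$.

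We have $\nu_w+\nu_{w'}\le\nu_{w+w'}$, strictly if the addition produces a carry. So a product of a small term with a small term or with an $e_w$ is small. Modulo small terms, $\sum e_w$ behaves like $\prod_i\exp(t_ic^{3^i})$ with $t_i^3=0$. In particular it is grouplike modulo small terms. Since $c$ is translation invariant modulo $3$, formula \eqref{O gr} shows that, modulo small terms, $O(e_w)$ is left multiplication by $e_w$ and kills $a_1$.

We arrange by induction on even $w\le6j$ that $\Phi_w-e_w$ and $J_w$ are small. This holds for $w\le6$. Replacing $u$ by $(1-r)u$ with $r\in\U_w$ changes $\Phi_w$ by $-r1$ and changes nothing in lower weight.

\emph{Case $w\ne6\cdot3^i$.} Make the valuation of $\Theta=\Phi_w-e_w$ maximal. By (a), the reduced coproduct of $\Theta$ is $J_w(1\otimes1)$ plus small terms. So it suffices to show that $\Theta$ is small. Suppose it is not.

The leading form $\xi$ of $\Theta$ is not in $\gr\U$, but its reduced coproduct lies in $\gr\U\otimes\gr\U$. Using the coalgebra retraction we may assume that $\xi$ is primitive. By (b), $O(\Theta)(a_1)$ consists of small terms, so $\xi$ is admissible. Take $\ft$ with $h1=a_3$ in (b) and consider weight $w+3$. It shows that $[\xi^\sharp,\sigma_3]$ lies in $\gr\U+\FF(\ad c)^{\lfloor w/6\rfloor}\sigma_3$, hence in $\fg^{[3]}$.

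As $w$ is even, Theorem \ref{division} gives $\xi^\sharp\in\fg^{[3]}$. Now $\fg^{[3]}$ is spanned by $\fk^{[3]}$ and the powers $y^{3^i}$, $c^{3^i}$. The former powers are excluded by (c) and the latter by the weight. So $\xi\in\gr\U$, a contradiction.

\emph{Case $w=6\cdot3^i$, $i\geq1$.} Make the valuation of $\Theta=\Phi_w$ maximal. All contributions from lower weights have valuation $\ge-3\theta_{i-1}$. Suppose $\val(\Theta)\ge-3\theta_{i-1}$. By (a), some element of $\Rb$ would have an iterated coproduct whose part of weights $(\frac w3,\frac w3,\frac w3)$ is $(c^{3^{i-1}})^{\otimes3}$ modulo $(\gr\U)^{\otimes3}$. This is impossible, since $c^{3^{i-1}}\notin\gr\U$ and cubes vanish in the dual of $\Rb$.

So $\val(\Theta)<-3\theta_{i-1}$. The argument of the first case now shows that, after a change by $\U_w$, the leading form of $\Theta$ is a nonzero multiple of $c^{3^i}$. This defines $g_i$, and $\Phi_w-e_w$ and $J_w$ are then small.

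Finally, apply (b) to the two operators $\ft$ beginning in weight $5$. In weight $6j+5$, the operator $\gamma\ft\gamma^{-1}$ has valuation $\ge\val(h)-\nu_{6j}$. At this level it reduces to a nonzero constant times $(\ad c)^j\sigma_5$ or $(\ad c)^jm$.
\end{proof}

\section{The presentation of $L$}\label{sec pres}

\noindent
The exceptions in Theorem \ref{division} will be ruled out by varying $\varepsilon$. Put $\varepsilon_t=2^{1-t}$. Call $\varepsilon$ \emph{suitable} for the weight $n$ if $\varepsilon<\varepsilon_t$, where $t=\max(2,\lfloor\log_3n\rfloor)$.

\begin{prop}\label{comparison}
We have $\fp_n=\fk_n^{[3]}$ whenever $\varepsilon$ is suitable for $n$.
\end{prop}

\begin{proof}
The elements $x,\sigma_3,\sigma_5,m$ lie in $\fp$, and so does $\sigma_7$ by Lemma \ref{lem low}. They generate $\fk$ in weights $\le8$. There $\fk$ has the dimensions of the free Lie algebra on $\delta,s_3,s_5,s_7$, so \eqref{dims} settles these weights.

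Let $k\ge9$ be odd and assume the claim in weights $<k$. Fix $\varepsilon$ suitable for $k$. We prove the claim in weights $k$ and $k+1$.

\emph{Step 1: $H_i(L)=0$ for $i\ge3$ in weights $\le k+3$.} Let $\mathfrak d\subset\fk$ be generated by $\fk_{<k}$. The algebras $U(\mathfrak d)\subset\gr\U$ agree in weights $<k$. Nothing has weight $1$, so their bar complexes agree in homological degrees $\ge3$ and weights $\le k+3$. By Corollary \ref{cor g} they are exact there. Ranks can only drop under reduction, so the same holds for $\U$.

\emph{Step 2: dimensions.} By Step 1 and Proposition \ref{relations}, the reciprocal Hilbert series of $\U$ is $1-X^2-\sO+2\sS+\mathsf E$ modulo $X^{k+4}$. Here $\mathsf E$ has nonnegative coefficients, and it is divisible by $X^k$ by induction. Taking logarithms gives
\[
\sum_n(\dim\fk_n-\dim L_n)X^n\equiv\mathsf E\cdot(1+X^2+X^3)\pmod{X^{k+4}}.
\]
By Lemma \ref{generation}(2) and Proposition \ref{c power}, we have $\fp_n\supset\fk_n^{[3]}$ for $n=k+1$ and $n=k+3$. By \eqref{dims}, equality holds in both weights. Equality in weight $k+3$ forces the coefficient of $X^k$ in $\mathsf E$ to vanish. So $\dim\fp_k=\dim\fk_k^{[3]}$.

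Now $[\sigma_3,\fp_k]\subset\fp_{k+3}\subset\fg^{[3]}$. Theorem \ref{division} gives $\fp_k=\fk_k^{[3]}$, provided that for $k=3^T$ no word $a_J^{\,k/J}$ with $J\ge9$ occurs in $\gr\U$. It remains to prove this.

\emph{Step 3: coefficients of depth one.} Put
\[
\mu_a=\inf_{0\neq u\in\U_a}\big(v(u[a])+\varepsilon-\val(u)\big).
\]
Then $\mu_a=\infty$ for even $a\ge4$, and $\mu_9\ge1-2\varepsilon$ by Lemma \ref{lem low}.

Let $a<k$ be odd and let $\varepsilon'>\varepsilon$ be suitable for $a$. Choose a set of words onto whose span $U(\fk)_a1$ projects isomorphically. By induction, the same projection is an isometry on $\U_a$ for both $\varepsilon$ and $\varepsilon'$. A generator of $\fk$ of weight $a$ and depth $r$ therefore has a single lift $g$ of valuation $\varepsilon r$ and $\varepsilon'r$ respectively. In particular $v(g[a])\ge\varepsilon'(r-1)$. The coefficient $[a]$ vanishes on products, so Lemma \ref{generation}(1) gives
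\begin{equation}\label{mu1}
\mu_a\ge(\varepsilon'-\varepsilon)\frac{a-7}4,\qquad\text{and}\qquad\mu_a\ge(\varepsilon'-\varepsilon)\Big\lceil\frac{a-7}3\Big\rceil\ \text{ if }a\le25 .
\end{equation}

Next let $a=3^t$ with $3\le t\le T$. Let $h=s_3/2\zeta(3)$ and $u\in\U_a$. By Step 2, applied in weight $a$, the space $\fp_{a+3}$ lies in the algebra generated in weights $<a$. Hence $[h,u]$ is a sum of $hu'$, $\delta u''$ and products of elements of weights $<a$. In each summand, the valuations of the factors add up to at least $\val(u)+\varepsilon$.

Consider the depth two part of $[h,u]1$. Letting the letters commute shows $u'[a]=0$. By \eqref{depth two}, the coefficient of the monomial with $v_1$-degree $a/3$ is
\[
\pm\left(\binom a{a/3}-\binom a{a/3-1}\right)u[a],
\]
which has valuation $v(u[a])+1$. So $\mu_a+1\ge\min(\mu_b+\mu_{b'})$, over odd $b,b'\ge5$ with $b+b'=a+3$. Letting $\varepsilon'\to\varepsilon_{t-1}$ in \eqref{mu1}, we obtain
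\begin{equation}\label{mu2}
\mu_{27}\ge2-6\varepsilon,\qquad\mu_{3^t}\ge(\varepsilon_{t-1}-\varepsilon)\frac{3^t-11}4-1 .
\end{equation}

\emph{Step 4: the exceptional words.} Let $k=Jn$ with $J\ge9$. By Newton's identities for the stuffle product, the functional $[J,\dots,J]$ equals
\[
\sum_{\sum le_l=n}\ \pm\prod_l\frac{[Jl]^{e_l}}{l^{e_l}\,e_l!}.
\]
The coproduct of $\U$ does not lower valuations, and $v(e!)<e/2$ for $e\geq1$. So this functional vanishes on $\gr\U$ as soon as
\[
\eta_l:=\mu_{Jl}+(l-1)\varepsilon-v(l)
\]
is $\ge\frac12$ for $l<n$ and positive for $l=n$. Put $a=Jl$, which we may assume odd. Recall that $\varepsilon<\varepsilon_T$ and $v(l)\le v(a)-2$. If $a=3^t$, the bound on $\mu_9$ and \eqref{mu2} give the following.
\[
\begin{array}{c|c|c|c|c|c}
t&2&3&4&5&\ge6\\\hline
\rule{0pt}{14pt}\eta_l\ge&1-2\varepsilon&1-4\varepsilon&\frac{11}8-\frac{19}2\varepsilon&\min\big(\frac{17}4-50\varepsilon,\ \frac{13}4-32\varepsilon\big)&\frac{3^t-11}{2^{t+1}}+1-t
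\end{array}
\]
Each entry is positive for $\varepsilon<\varepsilon_t$ and at least $\frac12$ for $\varepsilon<\varepsilon_{t+1}$, as required.

Otherwise $3^t<a<3^{t+1}$ with $t<T$, and $a\ge5\cdot3^{s+2}$ for $s=v(l)$. Then \eqref{mu1} gives
\[
\mu_a\ge\frac{a-7}{2^{t+2}}\ge\frac{3^{s+4}-7}{2^{s+6}}\ge s+\frac12 .
\]
This completes the induction.
\end{proof}

\begin{thm}\label{presentation}
The algebra $\U$ has Hilbert series $1/(1-X^2-\sO+2\sS)$. The space $H_1(L)$ has Hilbert series $X^2+\sO$, both eigenspaces of $\iota$ on $H_2(L)$ have Hilbert series $\sS$, and $H_i(L)=0$ for $i\ge3$.
\end{thm}

\begin{proof}
The Hilbert series follows from Proposition \ref{comparison} and Corollary \ref{cor g}, and the vanishing from Step 1 above. The generators are independent in $H_1(L)$ because of their depth one parts. The Euler characteristic then shows that the bounds of Proposition \ref{relations} are attained.
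\end{proof}

\section{Totally odd multiple zeta values}\label{sec odd}

\noindent
Let $N\subset L$ be the ideal generated by $\delta$, and put $\mathfrak q=L/N$. This is a quotient of the motivic Lie algebra. The next result says that its relations are strongly free in the sense of \cite{an}.

\begin{prop}\label{quotient}
The Lie algebra $\mathfrak q$ is presented by the $s_k$ and by $\dim S_n$ relations in each weight $n$. It has homological dimension $2$, and $U(\mathfrak q)$ has Hilbert series $1/(1-\sO+\sS)$.
\end{prop}

\begin{proof}
The bracket of $r\mapsto Dr+r\psi$ with left multiplication by $\nu$ is left multiplication by $D\nu$. So $N$ consists of left multiplications by primitive elements of $R$. These elements form a free Lie algebra. By the Shirshov--Witt theorem $N$ is free, and $H_2(N)=0$.

By Theorem \ref{presentation}, the minimal resolution of $\CC$ over $\U$ has length $2$. Tensoring it with $U(\mathfrak q)$ computes $H_*(N)$. Hence the map
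\[
U(\mathfrak q)\otimes H_2(L)\longrightarrow U(\mathfrak q)\otimes H_1(L)
\]
given by the Fox derivatives of the relations is injective.

Choose the relations to be eigenvectors of $\iota$. The odd ones vanish at $\delta=0$, so the even ones present $\mathfrak q$. The derivative of an even relation with respect to $\delta$ vanishes at $\delta=0$. Therefore
\[
0\to U(\mathfrak q)\otimes H_2(L)^{\iota}\to\bigoplus_kU(\mathfrak q)\,s_k\to U(\mathfrak q)\to\CC\to0
\]
is exact.
\end{proof}

Up to nonzero factors, the entries of Brown's matrix $C_{n,r}$ are the coefficients of the totally odd words of weight $n$ and depth $r$ in the elements $s_{k_1}\cdots s_{k_r}1$.

\begin{thm}\label{main}
For all $n$ and $d$, we have
\[
\sum_{r\ge0}\dim\mathcal A^{\rm odd}_{n,r}\le\sum_{r\ge0}b_{n,r},\qquad\qquad
\sum_{r\ge d}\rank C_{n,r}\le\sum_{r\ge d}b_{n,r}.
\]
\end{thm}

\begin{proof}
Let $\mathcal J\subset R$ be the two-sided ideal generated by the coefficients of $A(-z)-A(z)^{-1}$. It is also generated by the even coefficients of $\log A(z)$. So it contains $a_2$, and the depth-graded algebra of $R/\mathcal J$ is free on the odd letters.

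The derivations of the $s_k$ commute with $\beta$ and with the antipode, so they preserve $\mathcal J$. Thus $N$ consists of left multiplications by elements of $\mathcal J$. It follows that the map $\U\to R/\mathcal J$, $u\mapsto u1$, factors through $U(\mathfrak q)$. By Proposition \ref{quotient}, its image $I_n$ in weight $n$ has dimension at most $\sum_rb_{n,r}$.

The graded dual of $\mathcal A$ is $U(\fg^{\mathfrak m})$, which acts on $R$ through $\U$. The dimension of $\mathcal A^{\rm odd}_{n,r}$ is the rank of the pairing between totally odd words of depth $r$ and elements of $U(\fg^{\mathfrak m})_n$ of depth $\ge r$. This rank is at most $\dim\gr^r_{\dep}I_n$. Summing over $r$ gives the first inequality.

Now filter $U(\mathfrak q)$ by the powers of its augmentation ideal, and let $\mathsf H=\sum h_{n,r}X^nY^r$ be the Hilbert series of the graded algebra. Products of more than $r$ generators have depth $>r$, so $\rank C_{n,r}\le h_{n,r}$. Vinberg's form of the Golod--Shafarevich inequality \cite{vi} states that, coefficientwise,
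\[
\frac{\mathsf H\cdot(1-\sO Y+\sS Y^2)}{1-Y}\ \ge\ \frac1{1-Y}.
\]
Since $\sS\le\sO^2/4$ coefficientwise, all $b_{n,r}$ are nonnegative. Multiplying by their generating series gives $\sum_{r<d}h_{n,r}\ge\sum_{r<d}b_{n,r}$. The sums over all $r$ agree by Proposition \ref{quotient}, and the second inequality follows.
\end{proof}

\medskip
\paragraph{\textbf{Outlook.}}
The relations of $\mathfrak q$ begin with the Ihara--Takao relations, but they may contain longer brackets. To bound each depth separately, one would like to know that the quadratic parts alone are strongly free. This would follow from Proposition \ref{quotient} if the longer brackets could be removed by a change of generators, which we have not been able to decide. Theorem \ref{presentation} concerns the Lie algebra generated by $\delta$ and the zeta elements. It does not decide whether the balanced quasi-shuffle product and the involution of \cite{bu2} give all relations among multiple q-zeta values.

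\end{document}
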